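# Dispatching to Heterogeneous Servers: A Near-Optimal Policy in Polynomial Time at Every Load

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jobs arrive as a Poisson stream, and each must be sent at once to one of $n$ exponential servers, each with its own queue. When the servers are identical, joining the shortest queue minimizes mean response time. When their speeds differ, the optimal policy solves an $n$-dimensional dynamic program, and the known optimality guarantees for tractable policies are asymptotic.

We give an efficient polynomial-time approximation scheme for this problem. For every $\epsilon>0$, it computes in time $F(\epsilon)\cdot\mathrm{poly}(\text{input size})$ a policy whose mean response time is within a factor $1+\epsilon$ of optimal. The only assumption is that the arrival rate is below the total service capacity. The scheme plans in a small virtual system and keeps the real system ordered below it by a coupling, following an idea of Akchen, Bozkurt and Lin for service recommendation. Near full load, rounding the service rates is not enough, because a small loss of capacity destroys stability. We therefore keep capacity exact and approximate only the capacity lost to idleness. We show that, on the fast servers, this loss is governed by one explicit convex function of the number of jobs they hold.

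## 1 Introduction

Few service systems are built from identical servers. Data centers mix several generations of hardware, and service operations employ workers of different speeds. In many such systems a job is assigned to a server when it arrives and cannot be moved later. The dispatcher must then weigh a wait at a fast server against immediate service at a slow one. Each choice also changes which servers may run out of work while jobs are waiting elsewhere.

For identical exponential servers, the shortest queue is optimal (Winston, 1977; Weber, 1978). For unequal speeds, only partial structure is known (Hajek, 1984; Hordijk and Koole, 1992). The literature has therefore developed heuristics, together with optimality results for particular limits of the load and the number of servers. This leaves a basic question: *can a nearly optimal dispatching policy be computed efficiently, for every set of speeds and at every load?*

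In this paper, we show that it can. Our starting point is the work of Akchen, Bozkurt and Lin (2026) on recommending congested services. They group services into rounded types and record a histogram of their states. They then solve this compressed system and run it as a virtual system on the randomness of the real one, keeping the two ordered by congestion. Their problem maximizes revenue over a finite horizon with customers who may balk, and they do not study classical dispatching. Here no job can be refused and the horizon is infinite, which requires a different virtual system.

### 1.1 Model Description

**Notation.** For a nonnegative vector $q$, let $|q|$ be the sum of its entries. We write $e_i$ for a unit vector, and $\wedge,\vee$ for coordinatewise minimum and maximum. For a set $B$ of servers, $\mu(B)=\sum_{i\in B}\mu_i$.

**Servers and jobs.** There are $n$ servers with rates $\mu_1\ge\dots\ge\mu_n>0$, given as rationals in binary. Each serves its own queue in order of arrival, with independent exponential service times. Jobs arrive as a Poisson process, and we choose the time unit so that its rate is $1$. Let $M(k)=\mu_1+\dots+\mu_k$, with $\mu_i=0$ for $i>n$. We extend $M$ to $[0,\infty)$ by linear interpolation, so $M$ is concave. We assume only that $M(n)>1$.

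**Policies and objective.** A policy assigns each job irrevocably on arrival. It may be randomized and may use the whole history of arrivals and completions. Let $Q(t)$ be the vector of queue lengths, including jobs in service, with $Q(0)=0$. The cost of a policy $\pi$ and the optimal cost are
$$\mathcal C(\pi)=\limsup_{t\to\infty}\frac1t\,\mathbb E_\pi\int_0^t|Q(u)|\,du,\qquad \mathrm{OPT}=\inf_\pi\mathcal C(\pi).$$
By Little's law, this is the problem of minimizing mean response time.

### 1.2 Contributions

**An approximation scheme (Section 3).** Our main result is the following.

> **Theorem 1 (Informal).** For every $\epsilon>0$, a policy of cost at most $(1+\epsilon)\mathrm{OPT}$ can be computed and run in time $F(\epsilon)\cdot\mathrm{poly}(\text{input size})$.

To our knowledge, not even a constant-factor guarantee valid for all speeds and loads was previously known for a polynomial-time algorithm.

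**Why rounding alone fails.** The spare capacity $M(n)-1$ may be exponentially small, so rounding the rates down can make the system unstable. Nor can we compare with a system in which jobs move freely between servers, since that bound can be off by a constant factor even for identical servers (Gupta and Walton, 2019).

We instead write the change in the number of jobs as arrivals, minus potential completions, plus potential completions *wasted* at idle servers. We keep the first two terms exact and approximate the third. No policy can waste much less on the fast servers than an explicit convex function $w$ prescribes (Lemma 5), and a fixed priority rule wastes little more (Lemma 6). Convexity then lets a plan remove an initial backlog at a cost linear in that backlog (Proposition 3). This is what carries a finite-horizon plan over to the infinite horizon.

**How much of the state is needed.** In the hardest regime, the plan uses only the total number of jobs and a histogram of the busy slow servers. Both are rounded and are reviewed only occasionally. Individual queue lengths enter only through the priority rule.

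**Scope.** The function $F$ grows extremely quickly, so the theorem is a statement about approximability and not a practical algorithm. We do not characterize the exact optimal policy.

### 1.3 Related Work

**Structure and heuristics.** Hajek (1984) proves that a switching curve is optimal for two servers. Hordijk and Koole (1992) show that a faster server should be preferred when its queue is also shorter, and Lemma 1(b) rests on a special case of this fact. Stidham and Weber (1993) survey such results. Heuristics include the never-queue rule (Shenker and Weinrib, 1989), one-step policy improvement (Krishnan, 1990), and index policies (Argon et al., 2009).

**Asymptotic optimality.** Shortest-queue routing is asymptotically optimal in heavy traffic with a fixed set of servers (Foschini and Salz, 1978; Eryilmaz and Srikant, 2012). With many servers and a fixed number of speeds, routing to idle servers makes waiting vanish (Stolyar, 2015), and speed-aware rules are asymptotically optimal (Weng, Zhou and Srikant, 2020; Bhambay and Mukhopadhyay, 2022). Proposition 2 uses the join-idle-queue rule of Lu et al. (2011).

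Closest to our main regime is the work of Gupta and Walton (2019) on identical servers under nondegenerate slowdown (Atar, 2012). For equal rates, our function $w$ reduces to their expression for idleness. Lines 1 and 4 of our routing rule are a speed-ordered form of their idle-one-first rule. The passage to unequal rates follows the usual conservation-law view of priority queues (Coffman and Mitrani, 1980). Our guarantee is not tied to any limit, and allows arbitrarily many distinct speeds.

**Approximation schemes through coupling.** We take from Akchen, Bozkurt and Lin (2026) the histogram of rounded types and the virtual system that is run on real randomness and ordered against the real system. They build on the rounding framework of Segev (2025). We choose thresholds by averaging over scales, in the manner of the shifting technique of Hochbaum and Maass (1985).

## 2 Preliminaries

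### 2.1 A Stationary Benchmark

**Lemma 1.** There is a stationary deterministic policy with a stationary queue process $Q^*$ such that:

- (a) $g:=\mathbb E|Q^*|\le\mathrm{OPT}$;
- (b) a job that finds $N$ jobs present is sent to one of the servers $1,\dots,N+1$;
- (c) $M(g)\ge1$.

We call $Q^*$ the *benchmark*. It is used only in the analysis.

**Lemma 2.** Let $x\ge8g$ be an even integer, and let $s=M(x)-1$. Then $s\ge1/x$, and for every $L\ge1$,
$$\mathbb P\Big(\max_{t\le Lx/s}|Q^*(t)|\ge x\Big)\le4000L\cdot\mathbb P(|Q^*|\ge x/2).$$

Both proofs are in Appendix A. We also use the following fact, valid for a nonnegative random variable $Z$ and any $a>0$:
$$\sum_{l\ge0}2^la\,\mathbb P(Z\ge2^la)\le2\,\mathbb EZ.\tag{1}$$

### 2.2 Tokens and Dummy Jobs

Give server $i$ an independent Poisson process of *tokens* with rate $\mu_i$. A token completes a job if the server is busy and is *wasted* otherwise. A policy sees the tokens of busy servers and can simulate those of idle servers with its own clocks. We may therefore assume that it sees all tokens.

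A policy may also keep a bookkeeping vector $q$, driven by the same assignments and tokens, and add *dummy jobs* to it at any time. By induction over events, $Q(t)\le q(t)$. It suffices to bound the average of $|q|$, which we call the *content*.

## 3 Approximation Scheme

### 3.1 Main Result

**Theorem 1.** There are a function $F$ and a deterministic algorithm that, given an instance and $\epsilon>0$, outputs in time $F(\epsilon)\cdot\mathrm{poly}(\text{input size})$ a policy with cost at most $(1+\epsilon)\mathrm{OPT}$. The policy obeys the same time bound per event.

Assume that $1/\epsilon$ is an integer and that $\epsilon$ is below a small absolute constant. The notation $O(\cdot)$ hides absolute constants, so it suffices to obtain the factor $1+O(\epsilon)$.

The algorithm builds a list of candidate policies, each with a numerical *label*, and returns one with the smallest label. We prove that every candidate costs at most $1+O(\epsilon)$ times its label, and that some label is at most $(1+O(\epsilon))\mathrm{OPT}$.

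Step 1 treats two boundary regimes. Steps 2–4 treat the remaining regime, in which there are many jobs and little spare capacity. Omitted proofs are in Appendix B.

### 3.2 Step 1: Few Jobs or Ample Capacity

Let $G_0$ be a large constant, depending only on $\epsilon$, that is fixed in Step 2.

**Proposition 1.** In time $F(\epsilon)\cdot\mathrm{poly}(\text{input size})$, one can build candidates whose costs are at most their labels. If $\mathrm{OPT}\le G_0$, one of these labels is at most $(1+O(\epsilon))\mathrm{OPT}$.

**Proposition 2.** If $G\ge G_0$ and $M(\lceil(1+\epsilon)G\rceil)\ge1+G^{-0.4}$, an explicit policy has cost at most $(1+2\epsilon)G$.

### 3.3 Step 2: Scales and Server Classes

**Configurations.** A *configuration* consists of a guess $G\ge G_0$ for $\mathrm{OPT}$ and two integers
$$L\in\{2^l\epsilon^{-12}:0\le l<\epsilon^{-3}\},\qquad x\in\{2^l\cdot8\lceil G\rceil:0\le l<4L_1/\epsilon\},$$
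where $L_1$ is the largest value of $L$. Define
$$s=M(x)-1,\qquad\tau=x/s,\qquad T=L\tau.$$
The configuration is *admissible* if $1/x\le s\le x^{-1/3}$. In that case $x^{4/3}\le\tau\le x^2$. The policy will work in *episodes* of length $T$, each cut into $J$ *blocks* of length $\Delta=T/J$.

**Constants.** Fix a rational $\gamma>0$, depending only on $\epsilon$, such that $\gamma x\le\epsilon G/2$ in every configuration. Set
$$b=\lceil\gamma x\rceil,\qquad\beta=\gamma^2/(8L_1),\qquad\kappa=\gamma^6/L_1,\qquad U=(C_0+3)x,$$
where $C_0$ is a large absolute constant. An additive error $O(b)$ is thus $O(\epsilon G)$. We then take $J$ large in terms of $\epsilon$, and finally take $G_0$ large.

The notation $O_*(\cdot)$ hides constants that may depend on $\epsilon$ but not on $J$ or $x$. The notation $o(\cdot)$ and the phrase *with high probability* (w.h.p.) refer to $x\to\infty$ with all constants fixed. They are uniform over instances and initial states.

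**Server classes.** The set $\mathcal A$ of *active* servers consists of all $i\le x$ with $\mu_i\ge1/(\epsilon^2T)$. Given a threshold $\theta$, an active server is *slow* if $\mu_i\le\theta/\tau$ and *fast* otherwise. Let $\mathcal S$ and $\mathcal F=\{1,\dots,f\}$ denote these two sets. We choose $\theta\in\{2^l/\kappa:0\le l<\lceil2/\kappa\rceil\}$ such that
$$\mu(\mathcal S)\le\kappa\theta s.\tag{2}$$
Such a choice exists. Each server contributes at most $2/\tau$ to the sum of $\mu(\mathcal S)/\theta$ over all choices, so this sum is at most $2s$.

A slow server has *type* $k=\lfloor J\tau\mu_i\rfloor$. There are $O_*(J)$ types. Let $m_k$ be the number of servers of type $k$, and let $\delta_k=kL/J^2$. For a server of type $k$,
$$0\le\mu_i\Delta-\delta_k\le L/J^2,\qquad\Delta/(2\epsilon^2T)\le\delta_k\le\theta L/J.\tag{3}$$

**Lemma 3.** Let $G\ge\max\{\mathrm{OPT},G_0\}$. Either the hypothesis of Proposition 2 holds, or some admissible configuration with guess $G$ has the following properties.

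- (a) The benchmark reaches $x$ jobs during $[0,T]$ with probability $O(\epsilon G/x)$.
- (b) The number $R$ of jobs that it sends during $[0,T]$ to servers of rate below $1/(\epsilon^2T)$ has mean at most $2\epsilon G$.
- (c) Its number of idle fast servers has mean at most $2x/\theta$.

### 3.4 Step 3: The Virtual System

**The waste function.** Let $\psi(\rho)=\rho/(1-\rho)$ and $\rho_\ell(y)=(M(\ell)-M(y))^+$. Let $\nu_\ell=\mu_\ell-\mu_{\ell+1}$ for $\ell<f$, and $\nu_f=\mu_f$. Define
$$w(y)=\sum_{\ell=1}^f\nu_\ell\,\psi(\rho_\ell(y))\quad\text{for }y\ge b,\qquad w(y)=w(b)\quad\text{for }y<b.$$

To interpret $w$, suppose that the fast servers hold $f+y$ jobs and that the $y$ fastest hold two each. Among the first $\ell$ servers, idle servers are then created at rate about $\rho_\ell(y)$ and refilled at rate $1$. Their number $I_\ell$ behaves like an M/M/1 queue with mean $\psi(\rho_\ell(y))$. The total rate of the idle fast servers is $\sum_\ell\nu_\ell I_\ell$.

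Number the blocks $r=0,\dots,J-1$. Let $X_r$ be the number of arrivals in block $r$ minus the number of fast tokens in it. A block is *calm* if this difference, counted from the start of the block, stays in $[-b,b]$ throughout.

**Lemma 4.** In every admissible configuration:

- (a) $s/2\le\mu(\mathcal A)-1\le s$.
- (b) For $y\ge b$, we have $\rho_\ell(y)\le1-\gamma/2$. The function $w$ is nonincreasing, is convex on $[b,\infty)$, and vanishes on $[x,\infty)$. Moreover, $w(b)\le4/(\gamma^2x)$, $\Delta w(b)\le b$, and $w(y+b)\le w(y)/(1+\gamma)$ for $y\ge b$.
- (c) All $J$ blocks are calm with probability at least $1-\gamma$.

**Lemma 5.** Condition on any state of the benchmark at the start of a block, with $N_{\mathcal F}$ jobs on the fast servers. W.h.p., either the block is not calm, or the benchmark wastes at least $\Delta\,w((N_{\mathcal F}-f)^++5b)-o(x)$ fast tokens in it.

**Plans.** Let $\hat X_r$ be $X_r$ clipped to $[-b,b]$ and rounded to the nearest multiple of $x/J^2$. A *target* is a vector with one entry per type, each a multiple of $x/J^3$ in $[0,x]$. A *plan* chooses a target $\zeta_r$ as a function of $\hat X_0,\dots,\hat X_{r-1}$, for $r=0,\dots,J$.

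An *initial state* is a pair $(V_{\rm in},z_{\rm in})$. Here $V_{\rm in}\le C_0x+b$ is a nonnegative multiple of $x/J^3$, and $z_{\rm in}=\zeta\wedge m$ for some target $\zeta$, with $|z_{\rm in}|\le V_{\rm in}+b$. The numbers of plans and of initial states are bounded in terms of $\epsilon$ alone.

**Dynamics.** The virtual system has a histogram $z_r$ of busy slow servers and a content $V_r$. Its surplus is $Y_r=V_r-f-|z_r|$. It starts from $z_0=z_{\rm in}\vee(\zeta_0\wedge m)$ and $V_0=\max\{f+|z_0|,V_{\rm in}\}$, and evolves by
$$\begin{aligned}z_{r+1}&=\big((1-\delta_k)z_{r,k}\big)_k\vee(\zeta_{r+1}\wedge m),\\V_{r+1}&=\max\big\{f+|z_{r+1}|,\;V_r+\hat X_r+\lceil\Delta w(Y_r)\rceil-\delta\cdot z_r\big\}.\end{aligned}\tag{4}$$
The *score* of a trajectory is $\frac1J\sum_{r<J}V_r+2\epsilon V_J$ if $\max_rV_r<U$, and $2U$ otherwise.

**Proposition 3.** In a configuration with $G\ge\mathrm{OPT}$ and properties (a)–(c) of Lemma 3, every initial state has a plan with expected score at most $(1+O(\epsilon))G+O(\epsilon^2)V_{\rm in}$.

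The plan follows a mixture of the benchmark and a system in which every server is busy. The second component has a small weight, proportional to $V_{\rm in}+G$. Because $w$ is convex, the mixture gains a steady downward drift, which removes the initial backlog.

### 3.5 Step 4: The Policy

Let $d=\lceil x^{0.05}\rceil$, $\mathcal H=\{i\le x:\mu_i\ge x^{-0.9}\}$ and $\mathcal E=\{i\le x:\mu_i\ge\beta/x\}$. For large $x$, we have $\mathcal H\subseteq\mathcal E\subseteq\mathcal F$, $|\mathcal H|\le2x^{0.9}$ and $\mu(\mathcal E)\ge1/2$. The *core* consists of $d+2$ jobs at each server of $\mathcal H$ and one job at every other fast server. We write $N_{\mathcal F}$ for the number of jobs on fast servers.

> **Routing rule.** Send a job to the first available option:
> 1. the fastest idle server of $\mathcal F$;
> 2. a server of $\mathcal H$ with fewer than $d+2$ jobs;
> 3. a marked slow server, which is then unmarked;
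> 4. the fastest server of $\mathcal E$ with exactly one job;
> 5. a server of $\mathcal E$ minimizing $q_i/\mu_i$.
>
> Dummy jobs follow the same rule, skipping line 3.

Servers outside $\mathcal E$ never hold more than one job, and inactive servers are never used. Define the *size* of a state by
$$\|q\|=\max\Big\{|q|,\ \max_i\frac{(q_i-2)^+}{2\mu_i}\Big\}.$$
A job placed when the content is $N$ leaves its server with
$$(q_i-2)^+/\mu_i\le\max\{x,2N\}.\tag{5}$$
For line 2, this follows from $dx^{0.9}\le x$. For line 5, it follows from $\min_{i\in\mathcal E}q_i/\mu_i\le N/\mu(\mathcal E)$.

A state is *ready* if $|q|\le C_0x$, $\|q\|\le U+4x$, the core is full, and $N_{\mathcal F}\ge f+3b$. At time zero we create a ready state with dummy jobs.

> **An episode from a ready state.** Round the content and the histogram of busy slow servers up to multiples of $x/J^3$, capping the histogram at $m$. Take the stored plan for this initial state. In block $r$:
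> - For each type $k$, mark idle servers until at least $\lfloor\zeta_{r,k}\wedge m_k\rfloor$ servers of that type are busy or marked.
> - Route arrivals by the rule above. Add a dummy job whenever $N_{\mathcal F}<f+3b$.
> - At the end of the block, erase all marks, fill the core with dummy jobs, and record $\hat X_r$.
>
> If the content exceeds $U+x$, erase all marks, fill the core, and halt the episode. If the episode ends with content above $C_0x$, run the recovery of Lemma 7.

Filling the core adds at most $2x$ jobs. By (5), the size is therefore at most $U+4x$ throughout an episode.

**Lemma 6.** Condition on the state at the start of a block, and fix an integer $j\in[b,x]$. W.h.p., the following hold until the block ends or the episode halts.

- (a) At most $d$ jobs are missing from the core, and no mark survives beyond time $x^{1.1}$ of the block.
- (b) Up to the first time that $N_{\mathcal F}<f+j+2b$, at most $\Delta w(j)+b/J+o(x)$ fast tokens are wasted.

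**Proposition 4.** Run an episode from any ready state with any plan, and drive (4) by the observed $\hat X_r$. With probability $1-O(\gamma)$, either $\max_rV_r\ge U$, or all of the following hold:

- the episode does not halt;
- the content is at most $V_r+O(b)$ throughout each block $r$;
- the final content is at most $V_J+O(b)$.

**Lemma 7.** From the final state of any episode, a recovery procedure reaches a ready state at expected cost $O(x\tau)$. Its duration has a second moment bounded uniformly over such states.

### 3.6 Step 5: Completing the Proof of Theorem 1

**The candidates.** Random routing in proportion to the rates gives $\mathrm{OPT}\le n/(M(n)-1)$. Let $G$ range over the values $G_0(1+\epsilon)^l$, up to the first one that exceeds this bound. The list contains:

- the candidates of Proposition 1;
- the policy of Proposition 2, with label $G$, whenever its hypothesis holds;
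- the policy of Step 4, for each admissible configuration.

In the last case, we store a best plan for each initial state and use the label
$$G'=\max\Big\{G,\ \max_{(V_{\rm in},z_{\rm in})}\Big(\min_{\text{plans}}\mathbb E[\text{score}]-\tfrac\epsilon2V_{\rm in}\Big)\Big\}.$$
We discard the candidate if $G'>2G$.

**Some label is small.** If $\mathrm{OPT}\le G_0$, apply Proposition 1. Otherwise, some guess satisfies $\mathrm{OPT}\le G\le(1+\epsilon)\mathrm{OPT}$. By Lemma 3, either Proposition 2 applies, or Proposition 3 gives a configuration with $G'\le(1+O(\epsilon))G$.

**Labels bound costs.** Only the policy of Step 4 remains to be checked. Call an episode together with its recovery a *cycle*. Let $N_{\rm start}$, $N_{\rm end}$ and $N_{\rm next}$ be the contents at the start of the episode, at its end, and at the start of the next episode.

Recovery runs only if $N_{\rm end}>C_0x$. Hence $N_{\rm next}\le N_{\rm end}$, and the expected cost of recovery is $O(\tau)N_{\rm end}\le\epsilon TN_{\rm end}$. If the episode halts, charge its unused time at rate $U$. The charged cost of the episode plus $2\epsilon TN_{\rm end}$ never exceeds $2UT$. Proposition 4 therefore gives
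$$\mathbb E[\text{charged cycle cost}+\epsilon TN_{\rm next}]\le T\big(\mathbb E[\text{score}]+O(b)\big)\le T\big(G''+\epsilon N_{\rm start}\big),$$
where $G''=G'+O(b)\le U$. Consequently, conditional on the past,
$$\mathbb E\big[\text{cycle cost}-G''\cdot\text{cycle duration}+\epsilon T(N_{\rm next}-N_{\rm start})\big]\le0.$$

Sum this inequality through the first cycle that ends after time $t$. Each cycle lasts at least until its first event or for time $T$, so the expected number of cycles is $O(t)$. Durations have bounded second moments, so the expected overshoot is sublinear in $t$. Since $N_{\rm start}\le C_0x$, the long-run cost is at most $G''\le(1+O(\epsilon))G'$.

**Running time.** There are polynomially many guesses, each with a bounded number of configurations, initial states, plans and noise histories. Each trajectory of (4) requires $J$ evaluations of $w$.

The variable $X_r$ is a difference of independent Poisson variables with total mean at least $\Delta$. By the Berry–Esseen theorem, a normal approximation gives the law of $\hat X_r$ within $o(1)$ in total variation. It thus gives all expected scores within $o(x)\le b$, an error that the bounds above absorb.

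During execution, the policy consults a fixed table and applies the routing rule. A large batch of dummy jobs is placed by binary search on the level in line 5. ∎

## 4 Conclusion

Mean response time with heterogeneous exponential servers can be approximated to any fixed accuracy in polynomial time, with no restriction on speeds or load. In the hardest regime, the fast servers matter to the plan only through one convex function, and the slow servers only through a coarse histogram.

We leave open whether the dependence on $1/\epsilon$ can be made polynomial, and whether the result extends to general service distributions.

## Appendix A: Omitted Proofs from Section 2

### A.1 Proof of Lemma 1

**An exchange property.** The optimal cost $h_\alpha$ with discount rate $\alpha>0$ is the limit of value iteration, started from zero, for
$$h(q)\leftarrow\frac{|q|+\min_kh(q+e_k)+\sum_l\mu_lh((q-e_l)^+)}{\alpha+1+M(n)}.$$
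This iteration preserves monotonicity. We claim that it also preserves
$$h(q+e_j)\le h(q+e_i)\qquad\text{whenever }j<i\text{ and }q_j=0.\tag{6}$$

For the arrival term, let $k$ be a minimizer at $q+e_i$. If $k\ne j$, use $k$ at $q+e_j$ and apply (6). If $k=j$, use $i$, which gives the same state. Tokens at servers other than $i$ and $j$ are handled by (6). It remains to show that
$$\mu_jh(q)+\mu_ih((q-e_i)^++e_j)\le\mu_jh(q+e_i)+\mu_ih(q).$$
If $q_i\ge1$, this follows from $h(q-e_i+e_j)\le h(q)\le h(q+e_i)$. If $q_i=0$, it follows from $h(q+e_j)\le h(q+e_i)$ and $(\mu_j-\mu_i)(h(q+e_i)-h(q))\ge0$.

The optimal policy that selects the smallest minimizing index thus never passes over an idle server of smaller index. It therefore satisfies (b).

**Vanishing discount.** The normalized discounted occupation measure of this policy has mean content $\alpha h_\alpha(0)$. Abel means are asymptotically bounded by Cesàro means, so $\limsup_{\alpha\to0}\alpha h_\alpha(0)\le\mathrm{OPT}$. These measures are therefore tight.

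Along a subsequence, both the measures and the policies converge pointwise. Each balance equation has finitely many terms, so the limit measure is invariant for the limit policy. Fatou's lemma gives (a). Finally, flow balance and Jensen's inequality give $1=\sum_i\mu_i\mathbb P(Q_i^*>0)\le\mathbb EM(|Q^*|)\le M(g)$. ∎

### A.2 Proof of Lemma 2

Let $p_k=\mathbb P(|Q^*|=k)$. Level crossing gives $p_k\le M(k+1)p_{k+1}$. If $s<1/x$, then $p_{k+x/2}\ge e^{-1/2}p_k$ for all $k<x/2$. This forces $\mathbb P(|Q^*|\ge x/2)>1/4$, contradicting Markov's inequality.

Next, start from a state with at least $x$ jobs. Then $(x-|Q^*|)^+$ is dominated by an initially empty M/M/1 queue with arrival rate $1+s$ and service rate $1$. Let $u=x/(1000s)$. By Doob's inequality and $s\ge1/x$, the maximum of this queue over time $u$ has mean at most $su+4\sqrt{(2+s)u}<x/4$. So, with probability at least $1/2$, the benchmark keeps at least $x/2$ jobs for time $u$.

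Apply this at the first time the benchmark reaches $x$. By stationarity, the probability $P$ in the lemma satisfies $Pu/2\le(Lx/s+u)\,\mathbb P(|Q^*|\ge x/2)$. ∎

## Appendix B: Omitted Proofs from Section 3

### B.1 Proof of Proposition 1

If $\mu_1\ge1/\epsilon$, send every job to server 1. This costs $1/(\mu_1-1)$, while Lemma 1(c) gives $g\ge1/\mu_1$. Otherwise, the same lemma gives $g\ge\epsilon$. In this proof, $C$ denotes computable constants that depend only on $G_0$.

**Emptying the system.** Let $k_0=8\lceil G_0\rceil$. If $M(k_0)<1+1/k_0$, then $\mathrm{OPT}>G_0$ by Lemma 2, and we build no candidate. Otherwise, let $B$ be the shortest prefix of servers with $\mu(B)\ge1+1/(2k_0)$. Every rate in $B$ is at least $c=1/(2k_0^2)$.

Route at random within $B$, in proportion to the rates, until the whole system is empty. Let $\rho=1/\mu(B)$, let $N_B$ be the number of jobs in $B$, and define
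$$\Phi=\frac1{1-\rho}\sum_{i\in B}\frac{q_i^2}{\mu_i}+C'\big(1-(c/2)^{N_B}\big).$$
The first term has drift at most $-2N_B+2k_0/(1-\rho)$. When $N_B\ge1$, the second has drift at most $-C'(1-c/2)(c/2)^{N_B}$. For a large constant $C'$, the drift of $\Phi$ is thus at most $-N_B$ when $N_B\ge1$, and at most $C$ otherwise.

The servers outside $B$ empty in expected time at most $\sqrt{\Psi(q)}$, where $\Psi(q)=\sum_iq_i(q_i+1)/\mu_i^2$ is the sum of the second moments of the draining times. Starting with at most $x+1$ jobs, the expected holding cost in $B$ is therefore at most $C(x^2+\sqrt{\Psi(q)})$.

**The candidates.** Let $A$ be a large integer depending only on $\epsilon$. Let $x$ be one of the first $\lceil24AG_0/\epsilon\rceil$ powers $2,4,8,\dots$, and let $K=Ax^2$.

A *rule* starts from the empty state. At each arrival, it either dispatches the job to one of the first $x$ servers or stops, depending on the queue vector and the number of jobs dispatched so far. It must stop if it finds $x$ jobs or has already dispatched $K$. On stopping in state $q$, it sends the arriving job to server 1, empties the system as above, and restarts.

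Charge $(q_i+1)/\mu_i$ for each dispatch to server $i$, and charge $C(x^2+\sqrt{\Psi(q)})$ on stopping. These charges bound the expected cost of a cycle. The expected length of a cycle is at least the expected number of dispatches. By the renewal-reward theorem, the expected charge divided by the expected number of dispatches is a valid label. The number of rules and the size of each are bounded in terms of $\epsilon$. We compute each label from above, within a factor $1+\epsilon$.

**A good rule.** Suppose that $\mathrm{OPT}\le G_0$. Successive arrivals to the benchmark see a stationary sequence of states, each distributed as $Q^*$. For an arrival sent to server $i$, let $Z=(Q^*_i+1)/\mu_i$. Level crossing at each server gives $\mathbb EZ=g$. By (1), some allowed $x$ satisfies
$$x^2\,\mathbb P(Z>x^2)+x\,\mathbb P(|Q^*|\ge x/2)\le\epsilon/(4A).$$

Start empty and copy the benchmark's decisions, sharing its tokens, so that our queues never exceed its queues. Stop early at the first arrival that has $Z>x^2$ or finds at least $x$ jobs in the benchmark. Lemma 1(b) shows that the copied decisions are allowed.

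If an arrival finds at least $x$ jobs, then the preceding $x/2$ arrivals each found at least $x/2$. So the probability of an early stop is at most
$$K\,\mathbb P(Z>x^2)+\frac{K+x}{x/2}\,\mathbb P(|Q^*|\ge x/2)\le\epsilon.$$
Each dispatch raises $\Psi$ by at most $2x^2Z$. The expected charge is thus at most $Kg+C(x^2+\sqrt{2x^2Kg})$, which is at most $(1+\epsilon)Kg$ for large $A$.

This randomized procedure has ratio at most $\varrho=(1+\epsilon)g/(1-\epsilon)$. Backward induction on the charge minus $\varrho$ times the number of dispatches gives a deterministic rule with ratio at most $\varrho$. ∎

### B.2 Proof of Proposition 2

Let $a=G^{-0.4}$ and $k=\lceil(1+\epsilon)G\rceil$. Use the shortest prefix of servers with total rate at least $1+a/2$. Its rates are at least $a/(2k)$. Unless it is a single server, they are also below $2$. It therefore splits into $O(\log G)$ groups, each with rates within a factor of two.

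Split arrivals at random among the groups in proportion to their total rates. Each group then has load $\rho\le1-a/3$. Within a group, use an idle server if there is one, and otherwise choose a server in proportion to its rate. A busy server $i$ receives jobs at rate at most $\rho\mu_i$, so the system is stable.

Consider a group of $h$ servers in steady state, and let $I$ be the number that are idle. When $I=j$, the busy servers have at least a fraction $1-2j/h$ of the group's rate. Level crossing gives $\mathbb P(I=j+1)\ge\mathbb P(I=j)$ for $j\le(1-\rho)h/2$. Hence $\mathbb P(I=0)\le2/((1-\rho)h)$.

For $l\ge1$, level crossing at server $i$ gives $\mathbb P(Q_i\ge l+1)=\rho\,\mathbb P(Q_i\ge l,I=0)$. It follows that $\mathbb E(Q_i-1)^+\le\mathbb P(I=0)/(1-\rho)$. Each group thus has at most $2/(1-\rho)^2$ waiting jobs on average. The total cost is at most $k+O(G^{0.8}\log G)\le(1+2\epsilon)G$. ∎

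### B.3 Proofs of Lemmas 3 and 4

**Lemma 3.** By (1), some allowed $x$ satisfies $x\,\mathbb P(|Q^*|\ge x/2)\le\epsilon G/L_1$. Lemma 2 then gives $s\ge1/x$, and gives (a) for every allowed $L$.

Suppose that $s>x^{-1/3}$. Concavity and $M(G)\ge1$ give $M(\lceil(1+\epsilon)G\rceil)-1\ge\epsilon Gs/x$. Since $x/G$ is bounded in terms of $\epsilon$, this is at least $G^{-0.4}$ for large $G$, and Proposition 2 applies. Otherwise, the configuration is admissible.

For (b), let $a=\epsilon^2L\tau$. The benchmark sends jobs to servers of rate below $1/a$ at rate $\phi(a)=\sum_{\mu_i<1/a}\mu_i\mathbb P(Q_i^*>0)$. The sum of $a\phi(a)$ over the allowed $L$ is at most $2g$. Some $L$ therefore has $a\phi(a)\le2\epsilon^3g$, and $\mathbb ER=T\phi(a)\le2\epsilon g$.

For (c), note that $\mu_x\le(M(x)-M(G))/(x-G)\le2s/x$ and $1/(\epsilon^2T)\le2s/x$. Inactive servers thus complete jobs at rate at most $2sg/x\le s$. By flow balance, the idle active servers have mean total rate at most $2s$. Each fast server has rate above $\theta/\tau$, which proves (c). ∎

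**Lemma 4.** The inactive servers among the first $x$ have total rate at most $x/(\epsilon^2T)\le s/2$, which gives (a).

For $y\ge b$, concavity gives $\rho_\ell(y)\le(1-\gamma)(1+s)\le1-\gamma/2$. Each $\rho_\ell$ is convex and nonincreasing, and $\psi$ is convex and increasing. Only terms with $\ell>b$ contribute to $w$, and
$$\sum_{\ell>b}\nu_\ell\le\mu_b\le2/b.\tag{7}$$
Hence $w(b)\le4/(\gamma^2x)$ and $\Delta w(b)=O_*(x/J)\le b$. Convexity and $w(x)=0$ give $w(y+b)\le(1-\gamma)w(y)$. This proves (b).

Within a block, the running difference has total drift $O_*(x/J)\le b/2$. Its martingale part has fourth moment $O(\Delta^2)=O_*(x^4/J^2)$. By Doob's inequality, the block fails to be calm with probability $O_*(J^{-2})$. A union bound gives (c). ∎

### B.4 Proof of Lemma 5

Let $y=(N_{\mathcal F}-f)^++4b$. Stop when the block ends, when it ceases to be calm, or when $b$ fast tokens have been wasted. In the last case we are done, because $\Delta w(b)\le b$. Before stopping, the fast servers hold at most $N_{\mathcal F}+2b$ jobs.

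Let $I_\ell$ be the number of idle servers among the first $\ell$, and let $\omega=\sum_\ell\nu_\ell I_\ell$ be the rate of waste. Put $h=\lceil2/\gamma^2\rceil$. For $\ell>y$, define $\Phi_\ell$ by
$$\Phi_\ell(0)=0,\qquad\Phi_\ell(I+1)-\Phi_\ell(I)=\frac{\min\{I+1,h\}}{1-\rho_\ell(y)}.$$
Let $\Phi=\sum_{\ell>y}\nu_\ell\Phi_\ell(I_\ell)$. We claim that, before stopping,
$$(1+\gamma)\,\omega+(\text{drift of }\Phi)\ge w(y).\tag{8}$$

*Case $I_f\le b$.* At most $N_{\mathcal F}+2b-f+I_f$ fast servers hold two or more jobs. So at most $y$ fast servers hold a number of jobs other than one. Therefore $I_\ell$ increases at rate at least $\rho=\rho_\ell(y)$, and it decreases at rate at most $1$.

The drift of $\Phi_\ell(I_\ell)$ is then at least $\psi(\rho)-I_\ell$ if $I_\ell<h$, and at least $-h$ otherwise. Since $\psi(\rho)\le2/\gamma\le\gamma h$, both bounds are at least $\psi(\rho)-(1+\gamma)I_\ell$. Summing with weights $\nu_\ell$ gives (8).

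*Case $I_f>b$.* Here $\omega\ge b\theta/\tau\ge\gamma\theta/x$. By (7), the drift of $\Phi$ is at least $-4h/(\gamma^2x)$. Now (8) follows from $w(y)\le4/(\gamma^2x)$ and $\theta\ge1/\kappa\ge4(h+1)/\gamma^3$.

By (7), $\Phi=O_*(1)$ and its jumps are $O_*(1/x)$. Its martingale part over the block thus has $L^2$ norm $O_*(1)$. The number of wasted tokens differs from $\int\omega$ by a martingale with second moment at most $b$. Integrating (8) shows that, w.h.p., a calm block wastes at least $\Delta w(y)/(1+\gamma)-o(x)$ tokens. Lemma 4(b) completes the proof. ∎

### B.5 Proof of Proposition 3

Run the benchmark on the arrivals and tokens that define $X_r$. We let $\zeta_r$ depend on its state at time $r\Delta$. That state is independent of $X_r,X_{r+1},\dots$, so backward induction yields a plan whose expected score is no larger.

At time $r\Delta$, let $N_r^*$ be the number of benchmark jobs on active servers, and let $z_r^*$ be its histogram of busy slow servers. Define
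$$\bar Y_r=(N_r^*-f-|z_r^*|+b)^+,\qquad\bar N_r=f+|z_r^*|+\bar Y_r.$$
The quantity $\bar N_r$ exceeds $N_r^*+b$ by at most the number of idle fast servers. By Lemma 3(c), $\mathbb E\bar N_r\le G+2b$.

**Slow servers.** Let $D_r$ be the number of slow completions in block $r$. Its compensator differs from $\Delta$ times the total rate of the initially busy slow servers by at most $\theta\Delta/\tau$ for each change of busy status in the block. Over the episode, there are at most $x$ plus twice the number of slow tokens such changes, which is $O_*(x)$ in expectation. The martingale parts are $O_*(\sqrt x)$ in mean. With (3), this gives
$$\mathbb E\sum_r|D_r-\delta\cdot z_r^*|=O_*(x/J)+o(x)\le\gamma b.\tag{9}$$
A busy server that receives no token stays busy. So, w.h.p.,
$$\sum_{r,k}\big((1-\delta_k)z_{r,k}^*-z_{r+1,k}^*\big)^+=O_*(x/J)+o(x).\tag{10}$$

**Increments of the benchmark.** Suppose that all blocks are calm and that the benchmark stays below $x$ jobs. By Lemma 1(b), it then sends at most $R$ jobs to inactive servers. Let $R_r$ be the number it sends in block $r$. Call block $r$ *low* if $N_r^*-f-|z_r^*|<-b$. We claim that, w.h.p.,
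$$\bar N_{r+1}-\bar N_r\ge X_r+\Delta w(\bar Y_r+5b)-\delta\cdot z_r^*-E_r,\tag{11}$$
where
$$E_r=|D_r-\delta\cdot z_r^*|+R_r+o(x)+\mathbf 1\{r\text{ is low}\}\,\big(X_r+\Delta w(b)\big).$$
If $r$ is not low, then $\bar N_{r+1}-\bar N_r\ge N_{r+1}^*-N_r^*$, and (11) follows from Lemma 5 and conservation of jobs. If $r$ is low, then $\bar Y_r=0$, and the left side is at least $-D_r$.

A low block starts with more than $b$ idle fast servers. By Lemma 3(c), the low blocks have expected total length at most $2T/(\gamma\theta)$. Their contribution to $\sum_rE_r$ has three parts:

- By (2), the drifts of the $X_r$ have expected absolute sum $O(L\kappa x/\gamma)$.
- The martingale parts of the $X_r$ have maximal partial sum with mean $O(x\sqrt{L\kappa/\gamma})$.
- The terms $\Delta w(b)$ have expected sum $O(L\kappa x/\gamma^3)$.

Each of these is $O(\gamma b)$. With (9) and Markov's inequality, the sum of $E_r$ over every interval of blocks is at most $R+O(b)$, except with probability $O(\gamma)$.

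Let $\mathcal G$ be the event that this bound, (10) and (11) hold, that all blocks are calm, and that the benchmark stays below $x$ jobs. By Lemmas 3(a) and 4(c), its complement has probability $O(\epsilon G/x)$.

**Plan construction.** Let $p=L^{-2/3}(V_{\rm in}+G)/x\le1$, and define
$$\tilde z_r=(1-p)z_r^*+pm,\qquad\tilde Y_r=(1-p)(\bar Y_r+5b)+px,\qquad\tilde V_r=f+|\tilde z_r|+\tilde Y_r.$$
Take $\zeta_r$ to be $\tilde z_r$ rounded up to the grid. Then $z_r\ge\tilde z_r$. Write $t_r=r\Delta$. Unrolling (4) and using (3) and (10), we obtain on $\mathcal G$
$$|z_r|-|\tilde z_r|\le V_{\rm in}\,e^{-t_r/(2\epsilon^2T)}+O(b).\tag{12}$$

**Ordering of the two systems.** Let $\Gamma_r=V_r-\tilde V_r$. If $Y_r\ge\tilde Y_r$, convexity and $w(x)=0$ give $w(Y_r)\le(1-p)w(\bar Y_r+5b)$. Also, $\tilde V_{r+1}-\tilde V_r=(1-p)(\bar N_{r+1}-\bar N_r)$. If in addition $Y_{r+1}>0$, then (4) and (11) give
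$$\Gamma_{r+1}-\Gamma_r\le(1-p)E_r+p\,(X_r-\delta\cdot m)+x/J^2+1.\tag{13}$$
If instead $Y_r<\tilde Y_r$ and $Y_{r+1}>0$, the same bound holds with an extra term $\Delta w(b)\le b$.

By (3) and Lemma 4(a), $\mathbb EX_r-\delta\cdot m\le-s\Delta/4$. Let $\Xi=\max_r|\sum_{l<r}(X_l-\mathbb EX_l)|$. Doob's inequality gives $\mathbb E\Xi\le4\sqrt L\,x$.

Fix $r$. Let $r'\le r$ be the last index with $Y_{r'}<\tilde Y_{r'}$, or $r'=0$ if there is none. In the first case, $\Gamma_{r'}$ is bounded by the right side of (12) at $r'$. In the second case, $\Gamma_0\le V_{\rm in}$. Summing (13) from $r'$ to $r$ gives
$$\Gamma_r\le V_{\rm in}e^{-t_{r'}/(2\epsilon^2T)}-\frac{ps}4(t_r-t_{r'})+2p\,\Xi+R+O(b).$$
Since $L\ge\epsilon^{-12}$, we have $ps\epsilon^2T/4\ge V_{\rm in}$. The first two terms therefore sum to at most $V_{\rm in}\chi(t_r)$, where $\chi(t)=\min\{1,e^{1/2-t/(2\epsilon^2T)}\}$. Also, $\tilde V_r\le\bar N_r+5b+2px$. Thus, on $\mathcal G$,
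$$V_r\le\bar N_r+V_{\rm in}\chi(t_r)+Z,\qquad Z=2p\,\Xi+2px+R+O(b).$$

**Cost comparison.** We have $\mathbb EZ=O(\epsilon G+\epsilon^2V_{\rm in})$. Both the average of $\chi(t_r)$ and $\chi(T)$ are $O(\epsilon^2)$. On $\mathcal G\cap\{Z\le x\}$, we have $\bar N_r\le x+b$, so every $V_r$ is below $U$.

The complement of this event has probability $O(\epsilon G+\epsilon^2V_{\rm in})/x$, and the score there is at most $2U=O(x)$. Taking expectations and using $\mathbb E\bar N_r\le G+2b$ proves the proposition. ∎

### B.6 Proof of Lemma 6

**Holes.** For $j\ge0$, let $c^j$ be the core together with a second job at each server of $\mathcal E\setminus\mathcal H$ with index at most $j$. Then $|c^j|\le f+j+b$. Let $H$ be the number of jobs missing from $c^j$, plus the number of marks.

While $H>0$, every arrival reduces $H$ by one. A token can raise $H$ only at a fast server with $q_i\le c_i^j$. The other fast servers lie in $\mathcal E$ and hold at least $N_{\mathcal F}-|c^j|$ jobs. Each of them satisfies $q_i\le2\mu_i(x/\beta+\|q\|)$. Their total rate is therefore at least
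$$\frac{N_{\mathcal F}-|c^j|}{2(x/\beta+\|q\|)}.\tag{14}$$
While $N_{\mathcal F}\ge f+j+2b$, this is at least $c=\gamma\beta/3$. Since $s=o(1)$, $H$ is dominated by an M/M/1 queue with arrival rate $1-c/2$ and service rate $1$.

Initially $H=O(x)$. W.h.p., this queue empties by time $x^{1.1}$ and then stays at most $d$ for the next $\Delta=O_*(x^2)$ time units. The same domination holds for the number of jobs missing from the core alone, which starts at zero. Because $N_{\mathcal F}\ge f+3b$ at all times, taking $j=b$ proves (a).

**Waste.** While at most $d$ core jobs are missing, every server of $\mathcal H$ has at least two jobs. The rate of waste is then at most $dx^{-0.9}$. Its integral over the first $x^{1.1}$ time units is $o(x)$.

Afterwards $H\le d$, and $I_\ell$ increases at rate at most
$$a_\ell=\rho_\ell(j)+dx^{-0.9}+\beta\,\mathbf 1\{\ell\notin\mathcal E\}\le1-\gamma/4.$$
By line 1 of the routing rule, every arrival reduces $I_\ell$ when it is positive. So $I_\ell(I_\ell+1)/2$ has drift at most $a_\ell-(1-a_\ell)I_\ell$, with jumps of size $O(d)$. Stopping when $H$ exceeds $d$, we get
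$$\int I_\ell\,dt\le\Delta\psi(a_\ell)+Z_\ell,\qquad\mathbb E|Z_\ell|=O_*(d^2+d\sqrt\Delta)=O_*(x^{1.05}).$$

Now multiply by $\nu_\ell$ and sum over $\ell\notin\mathcal H$. These weights total at most $x^{-0.9}$, so the $Z_\ell$ contribute $o(x)$ w.h.p. The terms $\Delta\psi(a_\ell)$ with $\ell\in\mathcal E$ contribute at most $\Delta w(j)+o(x)$. The remaining weights total at most $\beta/x$, so they contribute at most $\Delta(\beta/x)(4/\gamma)\le b/J$.

The integrated rate of waste is thus $O(x)$ w.h.p., and the number of wasted tokens exceeds it by $o(x)$ w.h.p. This proves (b). ∎

### B.7 Proof of Proposition 4

Suppose that $\max_rV_r<U$. We work on the event that all blocks are calm and that the high-probability conclusions used below hold in every block. This excludes probability $O(\gamma)$. We argue up to a possible halt, and will see that none occurs.

**Slow servers.** Let $\hat z_r$ be the histogram of busy or marked slow servers just after the marking in block $r$. By Lemma 6(a), all marked servers are filled within time $x^{1.1}$. W.h.p., only $o(x)$ slow tokens occur in that time.

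By (3) and Chebyshev's inequality, the number of type-$k$ completions in the block is $\delta_k\hat z_{r,k}$, up to an error $O_*(m_k/J^2)+o(x)$. The marking step applies the same maximum as (4), up to rounding. Induction on $r$ gives
$$\sum_k|\hat z_{r,k}-z_{r,k}|=O_*(x/J)+o(x)\le b.$$
As $\delta_k=O_*(1/J)$, the total number of slow completions in the block is $\delta\cdot z_r$, up to an error $O_*(x/J^2)+o(x)$.

**Ordering of the two systems.** Let $N_r$ be the content at the start of block $r$, and let $\Gamma_r=N_r-V_r$. Then $\Gamma_0\le0$. Let $W_r$ be the number of fast tokens wasted in the block. Lemma 6(b) with $j=b$ gives $W_r\le2b$.

Suppose that a dummy job is added during the block to restore $N_{\mathcal F}\ge f+3b$. From the first such time on, the content is at most $f+|z_r|+O(b)\le V_r+O(b)$. By (4), $V_{r+1}\ge V_r-3b$. Hence $\Gamma_{r+1}=O(b)$.

Otherwise, conservation of jobs and (4) give
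$$\Gamma_{r+1}\le\Gamma_r+W_r-\Delta w(Y_r)+O_*(x/J^2)+o(x).$$
If $\Gamma_r<6b$, this is again at most $O(b)$. If $\Gamma_r\ge6b$, then $N_{\mathcal F}\ge f+Y_r+4b$ throughout the block. Lemma 6(b) with $j=\min\{\lceil Y_r\rceil+b,x\}$ then gives $W_r\le\Delta w(Y_r)+b/J+o(x)$. Over all blocks, increments of this last kind total $O(b)$.

Thus $\Gamma_r\le O(b)$ for all $r\le J$. Within block $r$, the content is at most $\max\{N_r,V_r\}+O(b)\le V_r+O(b)$. This is less than $U+x$, so the episode does not halt. ∎

### B.8 Proof of Lemma 7

**Policy construction.** During recovery, apply line 1 of the routing rule to all active servers, and use no marks. Let $c$ be the profile with $d+2$ jobs on $\mathcal H$, two on $\mathcal E\setminus\mathcal H$, and one on every other active server. Then $|c|\le3x$.

While $v=\|q\|$ exceeds $(C_0-2)x$, run the following *round*. Fill $c$ with dummy jobs, and then route for time $8v/s$. Add dummy jobs as needed to keep the content at least $v/8$. End the round early if the content reaches $2v$.

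After the last round, fill the core. For large $C_0$, the resulting state is ready.

**Waste in a round.** By (5), the size is at most $2v+1$ during a round. The argument for (14), applied to all active servers, gives a rate of at least $\beta/16$. The number $H$ of jobs missing from $c$ is therefore dominated by an initially empty M/M/1 queue with load $1-\beta/32$. In particular, $\mathbb E[(H+1)\mathbf 1\{H>d\}]$ is smaller than every fixed negative power of $x$, uniformly in time.

When $H\le d$:

- no server of $\mathcal H$ is idle;
- the number of idle servers in $\mathcal E$ increases at rate at most $dx^{-0.9}$;
- the number of idle active servers increases at rate at most $\beta+dx^{-0.9}$.

Apply the quadratic drift bound of Section B.6 in expectation. Averaged over time $8v/s$, these two idle counts have means at most $2dx^{-0.9}$ and $2\beta$. The mean rate of waste is thus at most $2dx^{-1.8}+2\beta^2/x+o(1/x)\le\beta s$. By Markov's inequality, at most $v/16$ tokens are wasted with probability at least $0.99$.

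**Progress in a round.** Arrivals minus active tokens have drift at most $-s/2$. The martingale part has variance at most $24v/s\le24vx$. For large $C_0$, it stays within $v/32$ of zero with probability at least $0.99$.

On these two events, the content at time $t$ of the round is at most
$$\max\{v+3x-st/2,\ v/8+1\}+v/8.$$
So the round does not end early, and the content is at most $v/2$ throughout its second half.

At the midpoint, each $i\in\mathcal E$ holds at most $2\mu_i(x/\beta+2v+1)$ jobs. In the second half, it receives a Poisson number of tokens with mean $4\mu_iv/s\ge4\mu_ivx^{1/3}$. By Chernoff's inequality and a union bound, w.h.p. every such server clears all the jobs that it held at the midpoint. Then (5) shows that the final size $v'$ is at most $v/2$.

Thus $v'\le v/2$ with probability at least $0.97$, and $v'\le2v+1$ always. It follows that $\mathbb E[(v')^2]\le v^2/2$. A round costs $O(v^2/s)$, and the first round has $v=O(x)$. Summing over rounds gives expected cost $O(x^2/s)=O(x\tau)$. A round lasts at most $8v/s$, so Minkowski's inequality bounds the second moment of the total duration. ∎
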